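# Sharp entropic repulsion for uniformly convex gradient interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the hard-wall problem for the Ginzburg–Landau $\nabla\varphi$ model with an arbitrary even, uniformly convex potential, in every dimension $d\ge2$. We find the exact logarithmic asymptotics of the probability of staying above a wall, and the shape of the conditioned interface. For $d\ge3$ we find its height up to an additive $o(1)$ and show that, once recentred, it converges to the unconditioned field. For non-Gaussian potentials only orders of magnitude were known. One step of the proof resembles the solidification of porous interfaces from the study of disconnection by Gaussian level sets.

## 1. Introduction

### 1.1 The problem and previous results

Let $d\ge2$. Let $V\in C^2(\mathbb R)$ be even, with $V(0)=0$ and $0<c_-\le V''\le c_+<\infty$. For an edge $e=(x,i)$ of $\mathbb Z^d$ write $\nabla h(e)=h(x+e_i)-h(x)$, and put
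$$H(h)=\sum_eV(\nabla h(e)),\qquad \|h\|^2=\sum_e\nabla h(e)^2 .$$
For finite $\Lambda\subset\mathbb Z^d$, let $P_\Lambda$ be the law with density proportional to $e^{-H}$ on functions $\varphi$ vanishing outside $\Lambda$. For $d\ge3$ these laws converge to a translation invariant law $P_{\mathbb Z^d}$ (see Section 3), and we set
$$1/G=\inf\{\|k\|^2:\ k\text{ finitely supported},\ k(0)=1\}.$$

A hard wall is the constraint $\varphi\ge0$ on a set of diameter of order $N$. It pushes the interface up, an effect called entropic repulsion [BEF, LM]. The problem is to find the probability of the constraint and the resulting height.

For the Gaussian potential $V(t)=t^2/2$ the answer is known.

- Bolthausen, Deuschel and Zeitouni [BDZ] found the sharp rate and the height $\sqrt{4G\log N}$ for $d\ge3$. Deuschel [De] treated zero boundary conditions.
- Deuschel and Giacomin [DG1] proved convergence of the recentred field.
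- Bolthausen, Deuschel and Giacomin [BDG] solved the case $d=2$.

Recent work gives finer asymptotics [FLW, LS] and treats other covariances [CP, FFM]. All of these results concern Gaussian fields.

For general $V$, the best results I know are those of Deuschel and Giacomin [DG2] from 2000. They obtain bounds of the right order, with constants that do not match. In particular, the height is of order $\sqrt{\log N}$ for $d\ge3$ and of order $\log N$ for $d=2$. This gap between the Gaussian and non-Gaussian theories is noted in [Bo]; see also [Ve, Remark 4].

### 1.2 New results

Let $\sigma$ be the surface tension, recalled in (T4) below, and define the stiffness $\bar a>0$ by $D^2\sigma(0)=\bar a\,\mathrm{Id}$. Define $m_N$ by
$$P_{\mathbb Z^d}(\varphi_0>m_N)=N^{-2}\quad(d\ge3),\qquad m_N=2\sqrt g\,\log N\quad(d=2),$$
where $g=g(V)$ is the constant of Belius and Wu, see (T6). Write $B_n=\{x\in\mathbb Z^d:|x|_\infty<n\}$.

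Let $U$ be a bounded Lipschitz domain; if $d\ge3$ we also allow $U=\mathbb R^d$. Let $D\subset U$ be the closure of a bounded Lipschitz domain. Let $\mathcal H$ be the completion of $C_c^\infty(U)$ in the Dirichlet norm, and let $u_D$ be the minimizer in
$$\operatorname{cap}_U(D)=\min\Big\{\int|\nabla u|^2:\ u\in\mathcal H,\ u=1\text{ a.e. on }D\Big\}.$$
Put $\Lambda_N=NU\cap\mathbb Z^d$ and $D_N=ND\cap\mathbb Z^d$.

**Theorem 1 (probability and shape).** Fix $b>0$ and let $\Omega_N=\{\varphi\ge(b-1)m_N\text{ on }D_N\}$, so that $b=1$ is the wall at height zero. Then
$$-\log P_{\Lambda_N}(\Omega_N)=\Big(\frac{\bar a\,b^2}{2}\operatorname{cap}_U(D)+o(1)\Big)\,m_N^2N^{d-2}.$$
Moreover, for every bounded open $O\subset U$,
$$\int_OE_{\Lambda_N}\Big[\big(\varphi_{\lfloor Ny\rfloor}/m_N-b\,u_D(y)\big)^2\,\Big|\,\Omega_N\Big]\,dy\to0 .$$

**Theorem 2 (height and local law).** Fix $K\ge1$. Let $A_N\subset\Lambda'_N$ be any sets with $B_{N/K}\subset A_N\subset B_{KN}$. Assume that $\Lambda'_N\subset B_{KN}$, or that $d\ge3$ and $\Lambda'_N=\mathbb Z^d$. Let $\varphi^+$ have law $P_{\Lambda'_N}(\,\cdot\mid\varphi\ge0\text{ on }A_N)$.

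1. If $d=2$, then $\varphi^+_0/\log N\to2\sqrt g$ in $L^2$.
2. If $d\ge3$, then $E\varphi^+_0=m_N+o(1)$, and $(\varphi^+_x-m_N)_{x\in\mathbb Z^d}$ converges in law to $P_{\mathbb Z^d}$.

Since the sets are arbitrary, this holds uniformly over points in the bulk of the wall. It includes the case $A_N=\Lambda'_N$ of [DG2].

For $d\ge3$, the height is governed by the energy of a single spike,
$$\Gamma(s)=\inf\{H(k):\ k\text{ finitely supported},\ k(0)=s\}.$$

**Theorem 3 (value of $m_N$).** Let $d\ge3$. Then $\Gamma(m_N)\sim2\log N$. Moreover:

1. If $V(t)/t^2\to\kappa/2$ as $t\to\infty$, then $m_N^2\sim(4G/\kappa)\log N$.
2. For any $c_-<c_+$ there is a smooth $V$ with
$$\liminf_N\frac{m_N^2}{\log N}=\frac{4G}{c_+},\qquad\limsup_N\frac{m_N^2}{\log N}=\frac{4G}{c_-}.$$

Thus for $d\ge3$ the log-probability divided by $N^{d-2}\log N$ need not converge. The sharp answer has to be stated in terms of $m_N$.

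For $d=2$ the answer is universal. The constant $g$ is the coefficient of the logarithm in the covariance of the Gaussian scaling limit [BW, Remark 1.2]. If $V''$ is Hölder continuous, that covariance is $(-\bar a\Delta)^{-1}$, by the fluctuation–dissipation relation of [AW]. Hence $g=1/(2\pi\bar a)$, and for every such $V$ Theorem 1 reads
$$-\log P_{\Lambda_N}(\varphi\ge0\text{ on }D_N)\sim\frac1\pi\operatorname{cap}_U(D)\,(\log N)^2 .$$

### 1.3 The idea

Our argument resembles the scheme used by Nitzschner [Ni] for disconnection, which builds on [NS]. A rare event forces a displacement of the field on a porous set of uncontrolled geometry. A solidification estimate, uniform in that geometry, shows that the porous set acts as a solid body. The cost is then a capacity.

The Gaussian tools of [Ni] are not available here. In place of the harmonic decomposition, we use a transport coupling to write the conditioned field as $\varphi+w$, with $\varphi$ unconditioned. The porous set consists of the minimum points of $\varphi$ in mesoscopic boxes. The wall forces $w$ to be large at these points, and solidification extends this to all of $D_N$ (Section 6).

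To identify the cost, we compute the force exerted by the wall and integrate it in the wall height. This uses the Langevin coupling of Funaki and Spohn [FS] and Minty's monotonicity argument, in the form familiar from Murat–Tartar homogenization.

## 2. Tools

Constants $c,C$ may depend on $d$, $V$ and other fixed data, but not on $N$. Put
$$r_\ell=1\quad(d\ge3),\qquad r_\ell=\log\ell\quad(d=2).$$
"Lipschitz" refers to the norm $\|\cdot\|$. Each $P_\Lambda$ is invariant under $\varphi\mapsto-\varphi$. We use the following known results.

**(T1) Concentration and transport** [BL]. Let $\nu$ have density $e^{-W}$ on a Euclidean space, where $W-c_-|\cdot|^2/2$ is convex and may take the value $+\infty$. If $f$ is $\lambda$-Lipschitz, then
$$\log E e^{\theta(f-Ef)}\le\theta^2\lambda^2/(2c_-)\qquad(\theta\in\mathbb R).$$
For any event $\Omega$ of positive probability, there is a coupling $(X,X')$ of $\nu$ and $\nu(\cdot\mid\Omega)$ with
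$$E|X'-X|^2\le-(2/c_-)\log\nu(\Omega).$$

This applies, with the norm $\|\cdot\|$, to $P_\Lambda$, to $P_\Lambda$ conditioned to lie above a wall, and to the measures in (T4). In particular $f$ has Gaussian tails and variance at most $C\lambda^2$. For $k$ such functions, $E\max_if_i\le\max_iEf_i+C\lambda\sqrt{\log k}$.

**(T2) Discrete inequalities.** For a lattice cube $B$ of side $\ell\ge2$, let $\|h\|_B^2$ be the sum of $\nabla h(e)^2$ over edges inside $B$. Effective resistances in $B$ are at most $Cr_\ell$, that is,
$$\max_Bh-\min_Bh\le C\sqrt{r_\ell}\,\|h\|_B. \tag{2.1}$$
So for $d=2$, the value $\varphi_x$ is $C\sqrt{\log(1+\Delta)}$-Lipschitz under $P_\Lambda$, where $\Delta$ is the distance from $x$ to $\Lambda^c$.

For $d\ge3$ and finitely supported $h$, Sobolev's inequality gives $\|h\|_{\ell^{2d/(d-2)}}\le C\|h\|$. So the average over a set $S$ is $C|S|^{-(d-2)/(2d)}$-Lipschitz.

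Finally, for finitely supported $h$ (supported in $B_{KN}$ if $d=2$),
$$\sum_{x\in B_{KN}}h(x)^2\le C_KN^2\|h\|^2. \tag{2.2}$$

**(T3) Monotonicity** (FKG and Holley; see [DG2, Fu]). The finite-volume Gibbs measure with boundary condition $\xi$, conditioned on $\varphi\ge f$ with $f_x\in[-\infty,\infty)$, is positively associated. It is stochastically increasing in $\xi$ and in $f$.

**(T4) Surface tension.** For $q\in\mathbb R^d$, let $\mu_{n,q}$ be the law on functions $\psi$ on $(\mathbb Z/n\mathbb Z)^d$, pinned to zero at one site, with density
$$Z_n(q)^{-1}\exp\Big(-\sum_{(x,i)}V(q_i+\nabla\psi(x,i))\Big).$$
The convex functions $\sigma_n(q)=-n^{-d}\log(Z_n(q)/Z_n(0))$ converge to a function $\sigma$ [FS]. It is uniformly convex [GOS] and of class $C^2$ ([AD, Theorem 1.3], extending [AW]). By convexity and translation invariance, for every $x$,
$$E_{\mu_{n,q}}V'(q_i+\nabla\psi(x,i))=\partial_i\sigma_n(q)\to\partial_i\sigma(q).$$
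Lattice symmetry gives $\nabla\sigma(q)=\bar aq+o(|q|)$ as $q\to0$, with $\bar a>0$.

**(T5) De Giorgi–Nash estimate** ([DD]; see also [GOS, Appendix B]). There is $\alpha\in(0,1)$ with the following property. Suppose that
$$\partial_tw_t(x)=\sum_{y\sim x}a_t(x,y)\big(w_t(y)-w_t(x)\big)\quad\text{on }[0,R^2]\times B_R,$$
with symmetric coefficients in $[c_-,c_+]$. Then $|w_{R^2}(y)-w_{R^2}(0)|\le C(|y|/R)^\alpha\sup|w|$ for $y\in B_R$.

**(T6) The planar maximum** [BW, Theorems 1.1 and 1.4]. Let $d=2$. There is $g>0$ such that $\max\varphi/\log n\to2\sqrt g$ in $L^2$ under $P_{B_n}$. If $\Delta$ is the distance from $x$ to $B_n^c$, then for any fixed $C$ and $0<u<C\log\Delta$,
$$P_{B_n}(\varphi_x\ge u)\le\exp\Big(-\frac{u^2}{2g\log\Delta}+o(\log\Delta)\Big).$$

**The Langevin coupling** [FS]. Call a law *Gibbs on* a finite set $S$ if, given the other coordinates, its density on $S$ is proportional to $\exp(-\sum_{e\cap S\ne\emptyset}V(\nabla\varphi(e)))$.

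Take independent samples $\varphi,\varphi'$ of two such laws, with finite second moments. Freeze both outside $S$. On $S$, evolve both by
$$d\varphi_t(x)=-\partial_xH(\varphi_t)\,dt+\sqrt2\,d\mathsf B_t(x),$$
using the same Brownian motions. Each marginal law is preserved. The difference $w_t=\varphi_t-\varphi'_t$ is differentiable in $t$, and for $\zeta$ supported in $S$,
$$\sum_x\zeta(x)\,\partial_tw_t(x)=-\sum_eJ_t(e)\nabla\zeta(e),\qquad J_t=V'(\nabla\varphi_t)-V'(\nabla\varphi'_t)=a_t\nabla w_t, \tag{2.3}$$
where $c_-\le a_t\le c_+$.

## 3. Locality

Combining this coupling with parabolic regularity is a standard device; see for example [Mi].

**Lemma 3.1.** Let $S=\bigcup_i(x_i+B_R)\subset\Lambda$, where $\Lambda$ is finite and the cubes $x_i+B_{R+1}$ are disjoint. There is a coupling of $\varphi\sim P_\Lambda$ and $\varphi'\sim P_S$ such that $w=\varphi-\varphi'$ satisfies
$$|w(x_i+y)-w(x_i)|\le C(|y|/R)^\alpha\,Y_i\qquad(y\in B_R). \tag{3.1}$$
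Here $Y_i=\max_{x_i+B_{R+1}}(|\psi|+|\psi'|)$ for some $\psi\sim P_\Lambda$ and $\psi'\sim P_S$. If $d\ge3$, there is $\beta>0$ such that, for each $i$,
$$P\Big(\max_{x_i+B_{\sqrt R}}|w|>R^{-\beta}\Big)\le Ce^{-R^\beta}. \tag{3.2}$$

*Proof.* Run the Langevin coupling on $S$ for time $R^2$, starting from $\psi,\psi'$. The boundary values are frozen, so the maximum principle gives $|w_t|\le Y_i$ on the $i$-th cube and its boundary. Then (T5) gives (3.1).

Let $d\ge3$. By (T1) and (T2), $P(Y_i>R^{\alpha/4})\le CR^de^{-cR^{\alpha/2}}$. Outside this event, $w$ oscillates by at most $CR^{-\alpha/4}$ on $x_i+B_{\sqrt R}$. The averages of $\varphi$ and $\varphi'$ over this cube are centred and $CR^{-1/4}$-Lipschitz. They exceed $R^{-1/8}$ in absolute value with probability at most $Ce^{-cR^{1/4}}$. So any $\beta<\min(\alpha/4,1/8)$ works. ∎

Under $P_S$, the fields in the different cubes are independent translates of $P_{B_R}$.

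For $d\ge3$, (3.2) shows that each finite-dimensional marginal of $P_\Lambda$ is close to that of $P_{B_R}$, uniformly in $\Lambda\supset B_R$. Hence $P_\Lambda$ converges as $\Lambda\uparrow\mathbb Z^d$. The limit $P_{\mathbb Z^d}$ does not depend on the exhaustion, and is therefore translation invariant.

## 4. One-point tails for $d\ge3$

Put $p(s)=P_{\mathbb Z^d}(\varphi_0>s)$. The function $\Gamma$ is even and convex, and
$$\frac{c_-s^2}{2G}\le\Gamma(s)\le\frac{c_+s^2}{2G}. \tag{4.1}$$
It follows that $\Gamma((1\pm\delta)s)=(1+O(\delta))\Gamma(s)$, uniformly in $s$. Define $\Gamma_R\ge\Gamma$ like $\Gamma$, but with $k$ supported in $B_R$.

We use the following truncation. Let $f$ be finitely supported, with $f(x)>t>0$. Let $\mathcal C$ be the connected component of $x$ in $\{f>t\}$, and put $k=(f-t)\mathbf 1_{\mathcal C}$. Then $|\nabla k|\le|\nabla f|$ on every edge. If $|\mathcal C|\le R$, then $k$ is supported in $x+B_R$.

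If $f(0)=s$ and $H(f)\le2\Gamma(s)$, Sobolev's inequality gives $|\{f>\delta s\}|\le C\delta^{-2d/(d-2)}$. Truncating at $\delta s$, we obtain for $\delta\in(0,1)$ and $R\ge R(\delta)$ that
$$\Gamma_R((1-\delta)s)\le\Gamma(s)\qquad(s>0). \tag{4.2}$$

**Lemma 4.1.** As $s\to\infty$,
$$\sup_{\Lambda,x}P_\Lambda(\varphi_x\ge s)\le e^{-(1-o(1))\Gamma(s)},\qquad p(s)=e^{-(1+o(1))\Gamma(s)}.$$

*Proof.* Fix $\delta\in(0,1)$. For a finite edge set $\mathcal E$, let $H_{\mathcal E}$ be the part of $H$ coming from $\mathcal E$. We claim that
$$E_\Lambda e^{(1-\delta)H_{\mathcal E}}\le\delta^{-|\mathcal E|}. \tag{4.3}$$
The vector $\xi=(\nabla\varphi(e))_{e\in\mathcal E}$ ranges over a subspace of dimension $n\le|\mathcal E|$. By Prékopa's theorem its density there is $e^{-H_{\mathcal E}(\xi)}f(\xi)$, with $f$ even and log-concave. Thus $f(\xi/\delta)\le f(\xi)$. Convexity of $V$ gives $\delta H_{\mathcal E}(\xi/\delta)\ge H_{\mathcal E}(\xi)$. Therefore
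$$\int e^{-\delta H_{\mathcal E}}f=\delta^{-n}\int e^{-\delta H_{\mathcal E}(\xi/\delta)}f(\xi/\delta)\,d\xi\le\delta^{-n},$$
which proves (4.3).

*Upper bound.* Suppose $\varphi_x\ge s$, and truncate $\varphi$ at level $\delta s$.

If $|\mathcal C|>R$, the average of $\varphi$ exceeds $\delta s$ on some connected set of $R$ sites containing $x$. By (T1) and (T2), this has probability at most $C_R\exp(-c\delta^2s^2R^{(d-2)/d})$. For $R$ large depending on $\delta$, this is at most $C_Re^{-\Gamma(s)}$.

If $|\mathcal C|\le R$, then $H_{\mathcal E}(\varphi)\ge\Gamma((1-\delta)s)$, where $\mathcal E$ is the set of edges touching $x+B_R$. By (4.3), this has probability at most $C_\delta e^{-(1-\delta)\Gamma((1-\delta)s)}$.

*Lower bound.* Take $R$ as in (4.2), a minimizer $k$ for $\Gamma_R((1-\delta)s)$, and $\Lambda\supset B_R$. For some $M=M(\delta)$, the event $\{|\varphi|\le M\text{ on }B_{R+1}\}$ has probability at least $1/2$. Since $V(a+a')\le V(a)+V(a')+c_+|aa'|$, on this event
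$$H(\varphi+k)-H(\varphi)\le\Gamma(s)+C_\delta s .$$
Translating the event by $k$ gives
$$P_\Lambda\big(\varphi_0\ge(1-\delta)s-M\big)\ge\tfrac12e^{-\Gamma(s)-C_\delta s}.$$
Both bounds pass to $P_{\mathbb Z^d}$. Let $s\to\infty$ and then $\delta\to0$. ∎

The law of $\varphi_0$ under $P_{\mathbb Z^d}$ is symmetric, has unbounded support, and is log-concave as a limit of log-concave laws. So it has a positive density, $m_N$ is well defined, and $-\log p$ is convex. Lemma 4.1 gives
$$\Gamma(m_N)\sim2\log N,\qquad m_N\asymp\sqrt{\log N}.$$

Put $\theta=(\log N)^{-1/4}$. The slope of $-\log p$ over $[0,m_N]$ is at least $c\sqrt{\log N}$. By convexity, so are its slopes over $[m_N-\theta,m_N]$ and $[m_N,m_N+\theta]$. With $\omega=\exp(c(\log N)^{1/4})$, this gives
$$p(m_N+\theta)\le N^{-2}/\omega,\qquad p(m_N-\theta)\ge N^{-2}\omega. \tag{4.4}$$
Consequently
$$m_n=m_N+o(r_N)\quad\text{whenever }n\asymp N. \tag{4.5}$$
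For $d=2$, (4.5) is immediate from the definition.

**Proof of Theorem 3.** Suppose that $s_j\to\infty$ and $s_j^{-2}V(s_jt)\to\kappa t^2/2$ for all $t$. By convexity the convergence is locally uniform. So for fixed $R$ and $t$,
$$s_j^{-2}\Gamma_R(ts_j)\to\frac{\kappa t^2}{2}\min\{\|k\|^2:\ k(0)=1,\ \operatorname{supp}k\subset B_R\}.$$
The minimum tends to $1/G$ as $R\to\infty$. By (4.2) and $\Gamma\le\Gamma_R$, we get $\Gamma(s_j)/s_j^2\to\kappa/(2G)$. Together with $\Gamma(m_N)\sim2\log N$, this proves part 1.

For part 2, let $s_j=e^{j^2}$. Choose $V''$ smooth and even, with values in $[c_-,c_+]$, equal on $[s_j/j,js_j]$ to $c_-$ for odd $j$ and to $c_+$ for even $j$. Then $\Gamma(s_j)/s_j^2$ approaches each of the two bounds in (4.1) along a subsequence. By (4.5), for large $j$ some $m_N$ lies within distance $1$ of $s_j$. The claim follows. ∎

## 5. Extremes of the unconditioned field

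**Convention.** If $U=\mathbb R^d$, then in Sections 5–8 we replace $\Lambda_N$ by $B_{n(N)}$, for an arbitrary sequence $n(N)\ge N^2$.

This loses nothing. For finite $A$, the event $\{\varphi\ge s\text{ on }A\}$ has $P_{\mathbb Z^d}$-null boundary, and it has positive probability by FKG. One-site fourth moments are bounded uniformly in the volume. So its probability, the conditional law, and the first two conditional moments all converge as $n\to\infty$. Choosing $n(N)$ large enough transfers our conclusions to $P_{\mathbb Z^d}$.

From now on write
$$m=m_N,\qquad L=\lfloor N^{2/d}/\log N\rfloor .$$

**Proposition 5.1.** There is a sequence $0<\delta_N=o(r_N)$ with the following properties.

(i) For $(\Lambda,A)=(\Lambda_N,D_N)$, and also for $(\Lambda,A)=(B_N,B_N)$,
$$-\log P_\Lambda(\varphi\ge-m-\delta_N\text{ on }A)=o(N^{d-2}).$$

(ii) For large $N$ and every cube $B\subset D_N$ of side $L$,
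$$E_{\Lambda_N}\big(m+\min_B\varphi\big)_+\le\delta_N .$$

By symmetry we may prove the corresponding statements for maxima.

*Proof for $d\ge3$.* Take $\delta_N=4\theta$ and $R=\lceil(\log N)^{2/\beta}\rceil$. By (3.2), comparing both $P_\Lambda$ and $P_{\mathbb Z^d}$ with $P_{B_R}$,
$$p(s+\theta)-N^{-4}\le P_\Lambda(\varphi_x>s)\le p(s-\theta)+N^{-4} \tag{5.1}$$
for large $N$ and all $s$, whenever $x+B_R\subset\Lambda$.

(i) At such sites, (4.4) gives $P_\Lambda(\varphi_x>m+2\theta)=o(N^{-2})$. There are $O(RN^{d-1})$ other sites in $A$, and for them Lemma 4.1 gives the bound $N^{-2+o(1)}$. The sum of these probabilities over $A$ is $o(N^{d-2})$. The FKG inequality gives (i).

(ii) Place $k$ disjoint cubes $x_i+B_{R+1}$ in $B$, with $N^2(\log N)^{-C}\le k\le N^2$, and apply Lemma 3.1. The variables $\varphi'(x_i)$ are independent. By (5.1) and (4.4), each exceeds $m-2\theta$ with probability at least $\omega N^{-2}/2$. Hence
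$$P_{\Lambda_N}\big(\max_B\varphi<m-3\theta\big)\le e^{-k\omega N^{-2}/2}+kN^{-4}\le2N^{-2}.$$
Since $E(m-\max_B\varphi)_+^2\le m^2+C$, Cauchy–Schwarz gives (ii). ∎

*Proof for $d=2$.* Take $R=\lfloor\rho N\rfloor$, with $\rho\in(0,1)$ so small that $x+B_R\subset\Lambda_N$ for all $x$ within distance $L$ of $D_N$. Put $Q=\{0,\dots,L-1\}^2$ and $M=E_{B_R}\max_Q\varphi$.

Suppose $x+B_R\subset\Lambda\subset B_{N^2}$, and apply (3.1) to the single cube $x+B_R$. We have $EY_1\le C\log N$ by (T1), and both fields are centred. So
$$\big|E_\Lambda\max_{x+Q}\varphi-M\big|\le C(L/R)^\alpha\log N=o(\log N). \tag{5.2}$$

We claim that $M=m+o(\log N)$. The upper bound follows from (T6).

For the lower bound, fix $\varepsilon\in(0,1)$ and put $n=\lceil N^{1+\varepsilon}\rceil$ and $u=(1+\varepsilon/2)m$. There are $O(N^{2+\varepsilon})$ sites $x\in B_n$ with $x+B_R\not\subset B_n$. Each is at distance $\Delta\le N$ from $B_n^c$, and satisfies
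$$P_{B_n}(\varphi_x\ge u)\le N^{-2-2\varepsilon+o(1)}.$$
Indeed, for a small constant $\gamma>0$ this follows from (T1) and (T2) when $\Delta\le N^\gamma$, and from (T6) otherwise.

The overall maximum is $(1+\varepsilon+o(1))m$ in probability. So with probability tending to one, the maximum over the remaining sites is at least $u$. By (T1), its mean is at least $m-C\sqrt{\log N}$.

The remaining sites are covered by $N^{2\varepsilon+o(1)}$ cubes to which (5.2) applies. The maximal inequality in (T1) now yields
$$m\le M+C\sqrt\varepsilon\log N+o(\log N),$$
with $C$ independent of $\varepsilon$. This proves the claim.

Part (ii) follows from (5.2), because maxima have variance $O(\log N)$. For (i), cover $D_N$ by $O(\log^2N)$ translates of $Q$. Then (5.2) and (T1) give $\max_{D_N}\varphi\le m+o(\log N)$ with probability tending to one. For $(B_N,B_N)$ the same statement follows directly from (T6). ∎

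## 6. The conditioned field above the wall

For $s\in\mathbb R$, let $P^s=P_{\Lambda_N}(\,\cdot\mid\varphi\ge s\text{ on }D_N)$. Define the cost, the mean height and the mean flux by
$$F(s)=-\log P_{\Lambda_N}(\varphi\ge s\text{ on }D_N),\qquad h^s(x)=E^s\varphi_x,\qquad j^s(e)=E^sV'(\nabla\varphi(e)).$$
By (T1), we can realize $P^s$ as the law of $\varphi+w$, where $\varphi\sim P_{\Lambda_N}$ and $E\|w\|^2\le CF(s)$. Both $\varphi$ and $V'(\nabla\varphi)$ are centred. Hence $h^s=Ew$ and $|j^s(e)|\le c_+E|\nabla w(e)|$, so
$$\|h^s\|^2+\sum_ej^s(e)^2\le CF(s). \tag{6.1}$$

Fix $k\in C_c^\infty(U)$ equal to $1$ on $D$, and put $k_N=k(\cdot/N)$. A change of variables gives
$$e^{-F(s)}=Z^{-1}\int_{\{\varphi\ge0\text{ on }D_N\}}e^{-H(\varphi+sk_N)}\,d\varphi ,$$
where $Z$ is the normalizing constant of $P_{\Lambda_N}$. Differentiating gives the force exerted by the wall:
$$F'(s)=\sum_ej^s(e)\nabla k_N(e). \tag{6.2}$$

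By (6.1) and (6.2), $|(\sqrt F)'|\le CN^{(d-2)/2}$. Integrate this from $s_0=-m-\delta_N$, using Proposition 5.1(i) and $\delta_N=o(m)$. Uniformly in $b\ge0$, we obtain
$$F((b-1)m)\le C(b+o(1))^2m^2N^{d-2},\qquad |F'((b-1)m)|\le C(b+o(1))\,mN^{d-2}. \tag{6.3}$$

Let $\mathcal B$ be the family of cubes $Lz+\{0,\dots,L-1\}^d$, $z\in\mathbb Z^d$, that are contained in $D_N$. Let $T_N$ be their union. Then $|\mathcal B|\ge cN^{d-2}(\log N)^d$.

**Lemma 6.1 (solidification).** Fix $b>0$ and let $s=(b-1)m$. In the coupling above,
$$\frac1{|T_N|}\sum_{x\in T_N}E\,(bm-w(x))_+=o(r_N).$$

*Proof.* For any function $w$ and any choice of one point $x_B$ in each $B\in\mathcal B$, (2.1) and Cauchy–Schwarz give
$$\frac1{|T_N|}\sum_{x\in T_N}(bm-w(x))_+\le\frac1{|\mathcal B|}\sum_{B\in\mathcal B}(bm-w(x_B))_++C\sqrt{\frac{r_L}{|\mathcal B|}}\;\|w\| . \tag{6.4}$$
This is uniform over the porous set $\{x_B\}$, so that set may be random. Let $x_B$ be the minimum point of $\varphi$ in $B$. Since $\varphi+w\ge(b-1)m$ on $D_N$,
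$$(bm-w(x_B))_+\le\big(m+\min_B\varphi\big)_+ .$$
Take expectations in (6.4). The first term on the right is at most $\delta_N$, by Proposition 5.1(ii). By (6.3), the second is at most $C\sqrt{r_N}\,m(\log N)^{-d/2}$. This is $O(\sqrt{\log N})$ for $d=2$ and $o(1)$ for $d\ge3$. ∎

The matching upper bound comes from raising the boundary condition, a classical device in this subject.

**Lemma 6.2.** Let $(\Lambda,A)$ be as in Proposition 5.1(i), and let $b>0$. There is a function $h^\circ$, with $\sum_{x\in B_{KN}}h^\circ(x)^2=o(N^d)$ for every fixed $K$, such that
$$E_\Lambda[\varphi_x\mid\varphi\ge(b-1)m\text{ on }A]\le bm+\delta_N+h^\circ(x)\quad\text{for all }x.$$

*Proof.* Raise the boundary condition from $0$ to $bm+\delta_N$. By (T3) this increases the field. Subtracting the constant $bm+\delta_N$ then gives the inequality, with
$$h^\circ=E_\Lambda[\varphi\mid\varphi\ge-m-\delta_N\text{ on }A].$$
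By Proposition 5.1(i) and (T1), $\|h^\circ\|^2=o(N^{d-2})$. Now apply (2.2). ∎

## 7. The mean flux away from the wall

For an edge $e$, let $\bar f(e)$ be the average of $f$ over its two endpoints. Then $\nabla(f_1f_2)=\bar f_1\nabla f_2+\bar f_2\nabla f_1$.

**Lemma 7.1.** Let $B$ be a cube of side $\ell$ containing a set $S$ and all its neighbours. Let $\nu$ be a law on $\mathbb R^B$ that is Gibbs on $S$ and has finite second moments. Assume that $\operatorname{Var}_\nu(\varphi_x-\varphi_y)\le C_0r_\ell$ for $x,y\in B$. Put $h=E_\nu\varphi$ and $j=E_\nu V'(\nabla\varphi)$. Then
$$\sum_ej(e)\nabla\zeta(e)=0\quad\text{for all }\zeta\text{ supported in }S. \tag{7.1}$$
Moreover, for $\eta$ supported in $S$, $q\in\mathbb R^d$ and $v(x)=h(x)-q\cdot x$,
$$\sum_{e=(x,i)}\big(j(e)-\partial_i\sigma(q)\big)\,\bar v(e)\,\nabla(\eta^2)(e)\le Cr_\ell\|\eta\|^2, \tag{7.2}$$
where $C$ depends only on $d$, $c_\pm$ and $C_0$.

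*Proof.* Integration by parts gives $E_\nu\partial_xH=0$ for $x\in S$, which is (7.1).

For (7.2), assume $\eta\ne0$. Embed $B$ in a large torus, and take $\psi\sim\mu_{n,q}$ pinned outside $B$. The field $\varphi'(x)=q\cdot x+\psi(x)$ on $B$ is Gibbs on $S$. Its mean gradient is $q$, by translation invariance. By (T1) and (2.1), its increments in $B$ have variance at most $Cr_\ell$.

Run the Langevin coupling of $\varphi\sim\nu$ and $\varphi'$ on $S$, and put
$$z_t=w_t-\frac{\sum_x\eta(x)^2w_t(x)}{\sum_x\eta(x)^2},\qquad y_t=z_t-Ez_t .$$
The marginal laws do not depend on $t$. Hence $Ez_t=v-v_0$ for a constant $v_0$, and $EJ_t(x,i)=j(x,i)-\partial_i\sigma_n(q)$. Also $Ey_t(x)^2\le Cr_\ell$ on $B$, because $z_t(x)$ is an average of increments of $\varphi_t-\varphi'_t$.

Since $\sum\eta^2z_t=0$, (2.3) gives
$$\frac d{dt}\,\frac12\sum_x\eta^2z_t^2=-\sum_eJ_t\nabla(\eta^2z_t).$$
On each edge we have $J\nabla w\ge J^2/c_+$, $\overline{\eta^2}\ge\bar\eta^2$ and $\nabla(\eta^2)=2\bar\eta\nabla\eta$. Therefore
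$$\begin{aligned}J\nabla(\eta^2z)&=\overline{\eta^2}\,J\nabla w+2\bar\eta J\,\bar y\,\nabla\eta+J(\bar v-v_0)\nabla(\eta^2)\\&\ge-c_+\bar y^2(\nabla\eta)^2+J(\bar v-v_0)\nabla(\eta^2).\end{aligned}$$

Sum over edges and take expectations. The term with $v_0$ vanishes, by (7.1) and because $\sum_x\nabla(\eta^2)(x,i)=0$ for each $i$. Let $X_n$ be the left side of (7.2) with $\sigma_n$ in place of $\sigma$. Integrating in time gives
$$0\le\frac12E\sum\eta^2z_T^2\le\frac12E\sum\eta^2z_0^2+T\big(Cr_\ell\|\eta\|^2-X_n\big).$$
Divide by $T$ and let $T\to\infty$. Then let $n\to\infty$, using (T4). ∎

## 8. Proof of Theorem 1

Fix $b>0$ and let $s=(b-1)m$. Define a function and a vector field on $\mathbb R^d$ by
$$u_N(y)=\frac1m\,h^s(\lfloor Ny\rfloor),\qquad I_{N,i}(y)=\frac Nm\,j^s(\lfloor Ny\rfloor,i).$$
By (6.1) and (6.3), $I_N$ and the rescaled discrete gradient of $u_N$ are bounded in $L^2(\mathbb R^d)$. Apply (T2) and Rellich's theorem to the multilinear interpolation of $u_N$. Every subsequence then has a further subsequence along which
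$$u_N\to u\ \text{ in }L^2_{\rm loc},\qquad I_N\rightharpoonup I\ \text{ in }L^2,$$
with $u\in\mathcal H$. We identify $u$, and $I$ on $U\setminus D$.

**Step 1: above the wall.** Lemma 6.2 gives $u\le b$ a.e. Since $h^s=Ew$, Lemma 6.1 and Jensen's inequality give $u\ge b$ a.e. on $D$. Thus $u=b$ a.e. on $D$.

**Step 2: away from the wall.** The law $P^s$ is Gibbs on $\Lambda_N\setminus D_N$. By (T1) and (2.1), it satisfies the variance hypothesis of Lemma 7.1. Passing to the limit in (7.1) gives $\operatorname{div}I=0$ in $U\setminus D$.

Fix $\eta\in C_c^\infty(U\setminus D)$ and $\xi\in\mathbb R^d$. Apply (7.2) to $\eta(\cdot/N)$, with $\ell\le CN$ and $q=m\xi/N$. Since $q\to0$, (T4) gives $\nabla\sigma(q)=(m/N)(\bar a\xi+o(1))$.

Divide (7.2) by $m^2N^{d-2}$. The right side becomes $O(r_N/m^2)$, which tends to zero. On the left, the flux converges weakly and the other factors converge strongly. So
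$$\int(u(y)-\xi\cdot y)\,(I-\bar a\xi)\cdot\nabla(\eta^2)\,dy\le0 .$$
Test the equation $\operatorname{div}(I-\bar a\xi)=0$ against $\eta^2(u-\xi\cdot y)$. This turns the inequality into
$$\int\eta^2\,(I-\bar a\xi)\cdot(\nabla u-\xi)\,dy\ge0 .$$

As $\eta$ is arbitrary, at almost every point of $U\setminus D$ we have $(I-\bar a\xi)\cdot(\nabla u-\xi)\ge0$ for all rational $\xi$, and hence for all $\xi$. Take $\xi=\nabla u-\tau\zeta$, divide by $\tau$, and let $\tau\downarrow0$. This gives $(I-\bar a\nabla u)\cdot\zeta\ge0$ for every $\zeta\in\mathbb R^d$. Thus
$$I=\bar a\nabla u\quad\text{a.e. in }U\setminus D .$$

**Step 3: the shape.** The function $u\in\mathcal H$ is harmonic in $U\setminus D$ and equals $b$ on $D$. Since the domains are Lipschitz, $u=bu_D$. The limit does not depend on the subsequence, so $u_N\to bu_D$ in $L^2_{\rm loc}$. By (T1), the variance of $\varphi_x$ under $P^s$ is at most $Cr_N=o(m^2)$. This proves the second assertion of the theorem.

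**Step 4: the cost.** We have $\nabla k=0$ on $D$, and $k-u_D$ is orthogonal to $u_D$ in $\mathcal H$. So (6.2) gives
$$\frac{F'((b-1)m)}{mN^{d-2}}\to\int I\cdot\nabla k=\bar ab\int\nabla u_D\cdot\nabla k=\bar ab\operatorname{cap}_U(D).$$
This holds for every $b>0$. By (6.3), $F(-m)=o(m^2N^{d-2})$ and dominated convergence applies. Therefore
$$\frac{F((b-1)m)}{m^2N^{d-2}}=o(1)+\int_0^b\frac{F'((t-1)m)}{mN^{d-2}}\,dt\ \longrightarrow\ \frac{\bar ab^2}2\operatorname{cap}_U(D).\qquad∎$$

## 9. Proof of Theorem 2

We turn the averaged bounds of Section 6 into pointwise bounds by translating a comparison box. Fix a finite set $W\subset\mathbb Z^d$ containing $0$.

**Upper bound.** Let $n=\lceil3KN\rceil$, so that $B_{KN}\subset B_n-z$ for every $z\in B_{n/2}$.

Suppose first that $\Lambda'_N\subset B_{KN}$. By (T3), the field increases when we extend the wall to all of $\Lambda'_N$. It increases again when we enlarge both the domain and the wall to $B_n-z$, because the values outside $\Lambda'_N$ are then nonnegative. Thus
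$$E\varphi^+_y\le E_{B_n}[\varphi_{y+z}\mid\varphi\ge0\text{ on }B_n]\qquad(y\in W).$$
If instead $\Lambda'_N=\mathbb Z^d$, then (T3) and translation invariance give
$$E\varphi^+_y\le E_{\mathbb Z^d}[\varphi_{y+z}\mid\varphi\ge0\text{ on }[-n,n]^d\cap\mathbb Z^d].$$
In either case, average over $z\in B_{n/2}$ and apply Lemma 6.2 at scale $n$ with $b=1$. By (4.5),
$$E\varphi^+_y\le m_N+o(r_N)\qquad(y\in W). \tag{9.1}$$

**Lower bound.** Now let $n=\lfloor N/(3K)\rfloor$. Apply Lemma 6.1 at scale $n$, with $U=(-1,1)^d$, $D=[-\frac12,\frac12]^d$ and $b=1$. Here $\varphi\sim P_{B_n}$, the field $\varphi+w$ has law $P_{B_n}(\cdot\mid\varphi\ge0\text{ on }D_n)$, and $T_n$ is a cube of side of order $n$.

Averaging over the translates of $W$ contained in $T_n$, and using (4.5), we find a deterministic $z\in T_n$ with
$$\sum_{y\in W}E\,(m_N-w(z+y))_+=o(r_N). \tag{9.2}$$
Since $B_{n+1}-z\subset A_N$, the field $\varphi^+$ is constrained to be nonnegative on $B_n-z$ and on its boundary. By (T3), it dominates $(\varphi+w)(z+\cdot)$ on $B_n-z$. So we may couple the fields in such a way that
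$$\varphi^+_y\ge\varphi_{z+y}+w(z+y)\qquad(y\in W).$$

**Conclusion.** Put $X_y=\varphi^+_y-m_N-\varphi_{z+y}$. By (9.2), $E(X_y)_-=o(r_N)$. By (9.1), $EX_y\le o(r_N)$. Hence
$$E|X_y|=o(r_N)\qquad(y\in W).$$
In particular, $E\varphi^+_0=m_N+o(r_N)$.

For $d=2$, (T1) gives $\operatorname{Var}\varphi^+_0\le C\log N$, and part 1 follows.

For $d\ge3$ we have $r_N=1$, so $X_y\to0$ in $L^1$. The field $\varphi_{z+\cdot}$ has law $P_{B_n-z}$, and $B_n-z\supset B_{n/2}$. By Section 3 this law converges to $P_{\mathbb Z^d}$. Since $W$ was arbitrary, part 2 follows. ∎
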